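\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title{Lower curvature bounds and Ricci flow without a volume assumption.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\cC$ be the cone of nonnegative curvature operators, or the cone of operators with nonnegative complex sectional curvature. We consider a complete manifold with $\R+\eps\Id\in\cC$, $\eps\le1$, whose scalar curvature has average at most $\Lambda$ on every unit ball. We show that it admits a Ricci flow on $[0,\Lambda^{-C}]$ which satisfies $\R+\Lambda^C\eps\Id\in\cC$ and $\|\R\|\le\Lambda^C/t$, where $C$ depends only on the dimension. The manifold may be arbitrarily collapsed.

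A bound on the mean scalar curvature is also necessary for such a flow to exist, and it is equivalent to the non-collapsing of local universal covers. Applications include a finiteness theorem which needs neither a lower volume bound nor a pointwise upper curvature bound.
\end{abstract}

\section{Introduction and statement of the results}

To use the Ricci flow on manifolds with curvature bounded from below, one needs the flow to exist for a definite time and to keep a lower bound. Simon \cite{Si} obtained this for non-collapsed $3$-manifolds. In higher dimensions, Richard \cite{Ri} showed that lower bounds on many invariant curvatures persist along flows which are known to satisfy $|\scal|\le A/t+B$ with $A<\frac14$. For cones contained in nonnegative sectional curvature, he verified this bound when the initial balls have almost Euclidean volume. Bamler, Cabezas-Rivas and Wilking \cite{BCRW} then treated all non-collapsed initial metrics. Local versions are due to Hochard \cite{Ho}, Simon and Topping \cite{ST}, and Lai \cite{Lai}.

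Some extra assumption is needed, since a product with a small round $2$-sphere becomes singular almost at once. Volume is not the relevant quantity, though: a product with a short circle causes no trouble. In this paper we determine exactly which initial metrics can be smoothed, for the following two cones.

\begin{dfn}
We write $\cC_{CO}$ for the cone of nonnegative curvature operators. We write $\cC_{IC2}$ for the larger cone of curvature operators with $\R(\zeta,\xi,\bar\zeta,\bar\xi)\ge0$ for all complex vectors $\zeta,\xi$. The notation $\R\ge_\cC-k\Id$ means that $\R+k\Id\in\cC$ at every point, where $\Id$ is the curvature operator of the unit sphere.
\end{dfn}

{\bf Throughout the paper, $n\ge3$ and $\cC$ is either $\cC_{CO}$ or $\cC_{IC2}$.} Averages are denoted by $\fint$.

\begin{thm}\label{main}
There is a constant $C=C(n)$ with the following property. Let $(M^n,g)$ be a complete Riemannian manifold such that:
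\begin{enumerate}
\item $\R\ge_\cC-\eps\Id$ for some $\eps\in[0,1]$,
\item $\fint_{B(x,1)}\scal\le\Lambda$ for all $x\in M$, where $\Lambda\ge2$.
\end{enumerate}
Then there is a complete Ricci flow $(M,g(t))_{t\in[0,\Lambda^{-C}]}$ with $g(0)=g$ and
\[\R(g(t))\ge_\cC-\Lambda^C\eps\Id,\qquad \|\R(g(t))\|\le\frac{\Lambda^C}{t}.\]
\end{thm}

\begin{rem}
Petrunin \cite{Pe2} proved that $\int_{B(x,1)}\scal\le C(n)$ when $\sec\ge-1$. So the second assumption holds with $\Lambda=C/v$ if unit balls have volume at least $v$. For our two cones, Theorem \ref{main} therefore contains the existence theorem of \cite{BCRW}, with constants polynomial in $v$. We do not know whether it extends to the other cones of \cite{Ri,BCRW}, because we use Toponogov's theorem and the Harnack inequality.
\end{rem}

The assumption concerns a single scale, and it does not visibly prevent the curvature from concentrating in a small region. The next result says that it controls all smaller scales, and that it is necessary.

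\begin{thm}\label{equiv}
For a family of complete $n$-manifolds with $\R\ge_\cC-\Id$, the following properties are equivalent. In each of them the constants are uniform over the family and over the point $x$.
\begin{enumerate}
\item $\fint_{B(x,1)}\scal$ is bounded.
\item $r^2\fint_{B(x,r)}\scal$ is bounded for $r\in(0,1]$.
\item There are $T,A,K>0$ such that each manifold is the initial condition of a complete Ricci flow on $[0,T]$ with $\|\R\|\le A/t$ and $\R\ge_\cC-K\Id$.
\item There are $r\in(0,1]$ and $v>0$ such that, in the universal cover of $B(x,4r)$, the $r$-ball around a lift of $x$ has volume at least $v$.
\end{enumerate}
\end{thm}

The last property is known as bounded covering geometry, see \cite{HKRX,HRW}. Ricci flow smoothing when the local covers are almost Euclidean is studied in \cite{HKRX,HW}. Averages of the scalar curvature were used to control the K\"ahler-Ricci flow by Shi \cite{Shi} and by Ni and Tam \cite{NT}. Closest to our work, Chan and Lee \cite{CL} recently related such averages to the lifespan of the flow of \cite{CRW}. These results on averages concern nonnegatively curved manifolds.

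We now give some applications. Let $\mathcal F(n,D,\Lambda)$ be the class of closed Riemannian $n$-manifolds with
\[\R\ge_\cC-\Id,\qquad\diam\le D,\qquad\fint_M\scal\le\Lambda,\]
where $\Lambda\ge2$. The collapsing theory of Cheeger, Fukaya and Gromov \cite{CFG} becomes available for this class.

\begin{cor}\label{finite}
Every manifold in $\mathcal F(n,D,\Lambda)$ carries a metric with $|\sec|\le1$ and $\diam\le\Lambda^{C(n,D)}$, which is uniformly bi-H\"older to the given one. In particular:
\begin{enumerate}
\item $\mathcal F(n,D,\Lambda)$ contains finitely many diffeomorphism types of simply connected manifolds with finite $\pi_2$;
\item every Gromov-Hausdorff limit of manifolds in $\mathcal F(n,D,\Lambda)$ is bi-H\"older homeomorphic to a limit of $n$-manifolds with $|\sec|\le1$.
\end{enumerate}
\end{cor}

We also get a converse to Petrunin's inequality, and with it a stability result for almost nonnegative curvature.

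\begin{cor}\label{volume}
Suppose that $(M,g)\in\mathcal F(n,D,\Lambda)$ has nonzero Euler characteristic or a nonzero Pontryagin number. Then $\vol(M,g)\ge\Lambda^{-C(n,D)}$. If moreover $\R\ge_\cC-\eps(n,D,\Lambda)\Id$, then $M$ admits a metric with $\R\ge_\cC0$.
\end{cor}

\begin{ex}
A lower bound on the sectional curvature would not be enough. Let $S^1$ act on $S^4$ by the suspension of the Hopf action, and let $g_\delta$ be the quotient metric on $(S^4\times S^1(\delta))/S^1\cong S^4$. Write $r$ for the distance to a fixed point. O'Neill's formula gives $0\le\sec\le C/(\delta^2+\sin^2r)$, and the volume density in $r$ is a constant times $\delta\sin^3r/\sqrt{\delta^2+\sin^2r}$. As $\delta\to0$, the volume tends to $0$ while the mean scalar curvature stays bounded.
\end{ex}

Section \ref{prelim} collects the tools we quote. In Section \ref{flow} we construct the flow assuming $\fint_{B(x,r)}\scal\le\Lambda r^{-2-\sigma}$ at all small scales, for a small $\sigma>0$. It is essential that all constants there are polynomial and that $\sigma$ may be positive. In Section \ref{proofmain} we derive this assumption from the bound at scale one, by induction on the number of directions in which the manifold almost splits. This proves Theorem \ref{main}. The remaining statements are proved in Section \ref{appl}.

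\section{Preliminaries about Ricci flow and comparison geometry.}\label{prelim}

The letters $C$ and $c$ denote positive constants which depend only on $n$, unless other arguments are displayed. We set
\[\Theta(x,r)=2+r^2\fint_{B(x,r)}|\scal|.\]
Since $\Theta\ge2$, constants can be absorbed in powers of $\Theta$. When $\sec\ge-1$ and $s\le r\le2$, the Bishop-Gromov inequality gives two rules that we use freely. If $B(y,s)\subset B(x,r)$, then $\Theta(y,s)\le C(r/s)^n\Theta(x,r)$. Also, $\Theta(x,r)\le C(r/s)^2\sup_{y\in B(x,r)}\Theta(y,s)$.

\subsection{Ricci flow.}

Along a Ricci flow, a subscript $t$ refers to the metric $g(t)$. Let $\ell(x,t)$ be the least $k\ge0$ such that $\R+k\Id\in\cC$ at $(x,t)$. By \cite[Section 2]{BCRW},
\begin{equation}\label{ell}
\partial_t\ell\le\Delta\ell+\scal\cdot\ell+C\ell^2.
\end{equation}
Such inequalities are meant in the barrier sense, and then hold in the sense of distributions. As observed in \cite{BCRW}, the term $\scal\cdot\ell$ cancels the variation of the volume form when one integrates. We will use this for several other functions.

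The first one is $u=\scal+n^2\ell$. An operator with $\sec\ge0$ satisfies $0\le2\ric\le\scal\cdot g$, hence $2|\ric|^2\le\scal^2$. Applying this to $\R+\ell\Id$ we find
\begin{equation}\label{u}
\ell+\|\R\|\le Cu,\qquad\partial_tu\le\Delta u+(\scal+C\ell)u.
\end{equation}

Besides Shi's derivative estimates, we use the following two facts.
\begin{itemize}
\item If $B_0(x,r)$ is relatively compact and $\|\R\|\le k(t)$ on it, then it contains $B_t(x,r-C\int_0^t\sqrt k)$. This follows from \cite[Lemma 8.3]{Per}.
\item Suppose that $\|\R\|\le Q$ on a possibly incomplete manifold. Then there is a Ricci flow on it, defined for time $c/Q$, with $\|\R\|\le CQ$. Its initial metric agrees with the given one at all points whose $Q^{-1/2}$-ball is relatively compact. This is Hochard's lemma, see \cite[Proposition 4.2]{LT}.
\end{itemize}

\subsection{Dilations.}

Let $M$ be complete with $\sec\ge-\eps$. For $p\in M$ and $k\ge1$, the \emph{dilation} $\Phi_p^k$ is the gradient flow of $\frac12d(p,\cdot)^2$ at time $\log k$. We refer to \cite{Pe1} for its properties:
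\begin{itemize}
\item $\Phi^k_p(\gamma(s))=\gamma(ks)$ if $\gamma$ is a geodesic from $p$ which minimizes on $[0,ks]$. The ball $\bar B(p,r)$ is mapped onto $\bar B(p,kr)$.
\item On $\bar B(p,r)$, the map $\Phi_p^k$ is $ke^{C\eps k^2r^2}$-Lipschitz.
\item Gradient flows are stable under Gromov-Hausdorff convergence, and under uniform convergence of uniformly semiconcave functions.
\end{itemize}
Semiconcave functions can be smoothed with an arbitrarily small loss in their upper Hessian bound \cite{GW}. Hence, on $\bar B(p,r)$, the dilation is a uniform limit of smooth embeddings with almost the same Lipschitz bound.

\subsection{Local isometries.}

\begin{lem}\label{count}
Let $\pi:\hat M\to M$ be a local isometry, where $M$ is complete with $\sec\ge-1$. Let $r\le1$, suppose that $\hat B(\hat x,4r)$ is relatively compact, and put $x=\pi(\hat x)$. Let $m$ be the number of points in $\pi^{-1}(x)\cap\hat B(\hat x,2r)$. Then
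\[\vol\hat B(\hat x,r)\le m\vol B(x,r)\le\vol\hat B(\hat x,3r),\qquad\Theta(x,r)\le\frac{Cr^n}{\vol\hat B(\hat x,r)}.\]
\end{lem}

\begin{proof}
By lifting minimizing geodesics, each point of $B(x,r)$ has at most $m$ preimages in $\hat B(\hat x,r)$ and at least $m$ in $\hat B(\hat x,3r)$. So it suffices to show that $\int_{\hat B(\hat x,3r)}|\scal|\le Cr^{n-2}$. For complete manifolds this is Petrunin's inequality \cite{Pe2}.

To reduce to that case, scale so that $r=1$. Let $f$ be a smoothing of $d(\hat x,\cdot)$. Let $\ph=\chi(f)$, where $\chi$ is nonincreasing, equals $1$ up to $3.1$ and has a simple zero at $3.5$. The metric $\ph^{-2}\hat g$ on $\{\ph>0\}$ is complete. Its sectional curvatures are $\ph^2\sec+\ph(\ph_{11}+\ph_{22})-|\nabla\ph|^2\ge-C$, by Hessian comparison.
\end{proof}

We also need Guth's width theorem \cite{Gu}, in the form proved in \cite{LLNR,Pa}.

\begin{thm}\label{width}
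Suppose that all $r$-balls of a compact metric space have $n$-dimensional Hausdorff measure at most $c(n)r^n$. Then the space has a continuous map to an $(n-1)$-dimensional complex whose fibers have diameter at most $r$.
\end{thm}

\section{Ricci flow under a bound at all scales.}\label{flow}

We fix the exponents
\[a=8(n+1)(n+2),\qquad N=na+2,\qquad b=300na.\]

\begin{prop}\label{local}
There is $\Lambda_0(n)$ with the following property. Let $(M^n,g)$ be complete with $\R\ge_\cC-\Id$, and let $U$ be a bounded open set. Let $\Lambda\ge\Lambda_0$ and $\sigma\in[0,1/b]$, and assume that
\[\Theta(x,r)\le\Lambda r^{-\sigma}\qquad\text{for }x\in U,\ r\le\tfrac1{10}.\]
Put $\lambda(t)=\Lambda t^{-\sigma}$ and $T=\Lambda^{-b}$. Then there is a Ricci flow starting from $g$ on $\{x:\bar B(x,\frac1{10})\subset U\}\times[0,T]$ such that
\begin{equation}\label{control}
t\|\R\|\le\lambda(t)^a,\qquad\ell\le\lambda(t)^N.
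\end{equation}
\end{prop}

We keep these assumptions throughout the section. For $t\le T$ we have $t\le\lambda(t)^{-b/2}$, so both right hand sides in \eqref{control} are at most $t^{-1/100}$. The main point is that \eqref{control} improves itself.

\begin{prop}\label{apriori}
Let $t_0\le T$ and $\bar B_0(x,t_0^{1/3})\subset U$. Suppose that a Ricci flow starting from $g$ satisfies \eqref{control} on $\bar B_0(x,t_0^{1/3})\times(0,t_0]$. Then, at $(x,t_0)$,
\begin{equation}\label{better}
t\|\R\|\le\lambda(t)^{a-1},\qquad\ell\le\lambda(t)^{N-1}.
\end{equation}
\end{prop}

Each lemma in its proof only uses the flow on a ball of radius $t_0^{2/5}$ around the point considered. The lemmas are chained a bounded number of times, so we may apply them at nearby points and with smaller values of $t_0$.

Put $\lambda=\lambda(t_0)$ and $A=\lambda^a$. These numbers are as large as we wish, by the choice of $\Lambda_0$. \emph{Rescale the flow so that the time $t_0$ becomes $1$.} On $B_0(x,A^{10})$, which contains all the sets used below, we then have
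\begin{equation}\label{scaled}
\|\R\|\le At^{-5/4},\qquad\ell\le\kappa t^{-1/4},\qquad\ell(\cdot,0)\le t_0,
\end{equation}
where $\kappa=\lambda^Nt_0\le A^{-100n}$. We also have $\fint_{B_0(z,L)}u(\cdot,0)\le C\lambda L^{-2}$ for $L\ge1$. From \eqref{scaled}, $g(t)\le2g(s)$ and $d\vol_t\le2\,d\vol_s$ for $s\le t$. At time $0$ and at times $t\ge c$, the comparison theorems hold with their Euclidean constants up to a factor $2$.

\subsection{Integral estimates.}

\begin{lem}\label{integral}
There is $\beta=\beta(n)$ such that the following holds.
\begin{enumerate}
\item Suppose that $\|\R\|\le A't^{-5/4}$ on $(0,t_1]$, where $\lambda^2\le A'\le A$ and $t_1\le1$. Then, for $t\le t_1$ and $\beta\sqrt{A'}\le L\le A$, the set $V=B_0(z,L)$ satisfies
\begin{equation}\label{mass}
\int_Vu\,d\vol_t\le C\lambda L^{-2}\vol_0V,\qquad\vol_tV\ge\tfrac12\vol_0V.
\end{equation}
\item Let $s\in[0,\frac13]$ and $F\ge0$. Suppose that $w\ge0$ is locally Lipschitz on $B_0(z,A)\times[s,1]$ and
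\[\partial_tw\le\Delta w+(\scal+Ct^{-1/4})w+F(t-s)^{-1/2}.\]
Then, with suprema over this domain,
\begin{equation}\label{point}
\max_{t\in[1/2,1]}w(z,t)\le CA^n\big(\sup w(\cdot,s)+F\big)+CA^{-21}\sup\big(\sqrt{t-s}\,w\big).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $V_k=B_0(z,kL)$, and define
\[\ph=\min\{1,\,4L^{-2}d_t(\cdot,\partial V_{k+1})^2\}\]
on $V_{k+1}$, and $\ph=0$ elsewhere. Distances shrink by at most $C\sqrt{A'}$, so $\ph=1$ on $V_k$ if $\beta$ is large. The lower Ricci bound gives $(\partial_t+\Delta)\ph\le CL^{-2}\mathbf 1_{V_{k+1}}+Ct^{-1/4}\ph$. Let $w$ satisfy the differential inequality of part 2. Differentiating $\int w\ph\,d\vol_t$ and using Gronwall's lemma, we get for $t\in[s,t_1]$
\begin{equation}\label{step}
\int_{V_k}w\,d\vol_t\le C\int_{V_{k+1}}w\,d\vol_s+CF\vol_0V_{k+1}+\frac C{L^2}\int_s^{t_1}\!\!\int_{V_{k+1}}w.
\end{equation}

For part 1, take $w=u$, $s=F=0$ and $k=1$. Since $\partial_t\,d\vol=-\scal\,d\vol$, we have $\int_0^{t_1}\int_{V_2}u\le2\vol_0V_2$. This gives the first inequality in \eqref{mass}. Integrating it in time gives the second.

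For part 2, take $A'=A$, $t_1=1$ and $L=\beta\sqrt A$. Iterating \eqref{step} $n+21$ times yields
\[\int_{V_1}w\,d\vol_t\le C\Big(\sup w(\cdot,s)+F+A^{-n-21}\sup\big(\sqrt{t-s}\,w\big)\Big)\vol_0V_1.\]
Fix $t\ge\frac12$ and let $r=cA^{-1/2}$. Pull back the flow on $[t-r^2,t]$ by the exponential map of $g(t)$ at $z$. On the ball of radius $4r$ the resulting metrics are uniformly Euclidean, and the potential is at most $Cr^{-2}$. Moser's mean value inequality, with the count of preimages from Lemma \ref{count}, gives
\[w(z,t)\le CF+C\sup_{t'\in[t-r^2,t]}\fint_{B_t(z,r)}w(\cdot,t').\]
Finally $B_t(z,r)\subset V_1\subset B_t(z,2L)$. By \eqref{mass} and Bishop-Gromov, $\vol_tB_t(z,r)\ge cA^{-n}\vol_0V_1$. This proves \eqref{point}.
\end{proof}

Applied to $w=\ell$ with $s=0$, \eqref{point} gives $\ell(x,1)\le CA^nt_0\le\lambda^{N-1}t_0$. This is the second half of \eqref{better}.

\subsection{The Harnack inequality under a negative lower bound.}

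Let $\tau=t-\frac14$. Hamilton's tensors \cite{Ha} are $P_{ijk}=\nabla_i\ric_{jk}-\nabla_j\ric_{ik}$ and
\[\mathcal M_{ij}=\Delta\ric_{ij}-\tfrac12\nabla_i\nabla_j\scal+2\R_{ikjl}\ric_{kl}-\ric_{ik}\ric_{jk}+\tfrac1{2\tau}\ric_{ij}.\]

\begin{lem}\label{harnack}
For $t\in[\frac12,1]$ and all vectors $X,Y$,
\[\mathcal M(Y,Y)+2P(X,Y,Y)+\R(X,Y,X,Y)\ge-A^{-10}(1+|X|^2)|Y|^2.\]
\end{lem}

\begin{proof}
We use Brendle's formulation \cite{Br}. The tensors $\R$, $P$, $\mathcal M$ are the components of an algebraic curvature tensor $\mathcal S$ on space-time, and the left hand side above is $\mathcal S(X+\partial_t,Y,X+\partial_t,Y)$. Let $\mathcal K$ be the cone of space-time tensors with nonnegative complex sectional curvature. We need three facts from \cite[Sections 2--4]{Br}, none of which assumes anything about the sign of the curvature of the flow.
\begin{itemize}
\item For a suitable connection $\tilde\nabla$, the operator $\square=\tilde\nabla_t-\tilde\Delta$ satisfies $\square\mathcal S=\frac2\tau\mathcal S+\tilde Q(\mathcal S,\mathcal S)$. Here $\tilde Q$ is the symmetric bilinear form of the usual reaction term $2(\R^2+\R^\#)$, with contractions over spatial indices only.
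\item If $\mathcal S'\in\mathcal K$ vanishes on $(\zeta,\xi,\bar\zeta,\bar\xi)$, then $\tilde Q(\mathcal S',\mathcal S')(\zeta,\xi,\bar\zeta,\bar\xi)\ge0$.
\item Put $h=g+A^6\tau^{-2}dt^2$ and $Z=\ric+\frac1{2\tau}g$. Then $\tilde\nabla_Xh=Z(X,\cdot)\otimes dt+dt\otimes Z(X,\cdot)$ and $(\square-\frac1\tau)h=-2|Z|^2dt^2$. The constant factor $A^6$ plays no role in this computation.
\end{itemize}
All norms below are taken with respect to $h$. Let $\Id_h$ be the tensor of constant curvature $1$ for $h$, and extend $\R$ by zero in the time direction. The third fact and Shi's estimates give
\[|\tilde\nabla_X\Id_h|\le CA^{-2}|X|,\qquad|(\square-\tfrac2\tau)\Id_h|\le C,\qquad|\mathcal S-\R|\le\tau.\]
Let $m$ be the least nonnegative number such that $\mathcal S+m\Id_h\in\mathcal K$. Then $m\le\ell+C\tau$.

At a point where $m>0$, choose a unitary pair $\zeta,\xi$ on which $\mathcal S+m\Id_h$ vanishes. Extend it so that its spatial derivatives and its image under $\square$ vanish at this point. We write $[\,\cdot\,]$ for evaluation on $(\zeta,\xi,\bar\zeta,\bar\xi)$. The function $f=-[\mathcal S]/[\Id_h]$ is a lower barrier for $m$. In its evolution the terms in $2/\tau$ cancel. By the first two facts,
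\begin{align*}
(\partial_t-\Delta)f&\le-[\tilde Q(\mathcal S,\mathcal S)]+Cm+A^{-1}|\nabla f|\\
&\le2m[\tilde Q(\R,\Id_h)]+Cm+A^{-1}|\nabla f|.
\end{align*}
The B\"ohm-Wilking identity \cite[Lemma 2.1]{BW} in dimension $n+1$ gives $[\tilde Q(\R,\Id_h)]=\ric(\zeta,\bar\zeta)+\ric(\xi,\bar\xi)$. Complete $e_1=\zeta$, $e_2=\xi$ to a unitary basis, and let $K_{ij}=\R(e_i,e_j,\bar e_i,\bar e_j)$. Then $K_{ij}\ge-\ell$ and $K_{12}\le[\mathcal S]+C\le C$, so
\[2[\tilde Q(\R,\Id_h)]=4K_{12}+2\sum_{i\le2<j}K_{ij}\le\scal+C.\]
Thus $\partial_tm\le\Delta m+(\scal+C)m+A^{-1}|\nabla m|$.

To remove the gradient term, let $w=m^{1+1/A}$. Since $\scal\le CA$ and $|\nabla\log m|-|\nabla\log m|^2\le1$, we get $\partial_tw\le\Delta w+(\scal+C)w$. Now \eqref{point}, with $s$ decreasing to $\frac14$, gives $w\le A^{-20}$. So $m\le A^{-17}$ for $t\ge\frac12$. Evaluating $\mathcal S+m\Id_h$ on the pair $X+\partial_t$, $Y$ proves the lemma.
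\end{proof}

The Harnack inequality improves the curvature bound, but only at earlier times.

\begin{lem}\label{early}
For $t\le2^{-a}$ we have $\|\R\|\le\lambda^{n+1}t^{-5/4}$.
\end{lem}

\begin{proof}
Suppose that $\|\R\|\le A't^{-5/4}$ on $(0,1]$, where $A'=\lambda^\alpha$ and $n+1\le\alpha\le a$. We claim that $Q=\scal(x,\frac12)$ is at most $C\lambda^{\alpha-2}$. We may assume that $Q\ge\lambda$.

Tracing Lemma \ref{harnack} with $X=\dot\gamma/2$, we find along any path $\gamma$
\[\frac d{dt}\big(\tau\scal(\gamma(t),t)\big)\ge-\ric(\dot\gamma,\dot\gamma)_+-CA^{-10}(1+|\dot\gamma|^2).\]
Let $L=c\sqrt Q$ and $y\in B_{1/2}(x,L)$. Consider the path which waits at $x$ until a time $t_1\in[\frac12,\frac58]$, follows a minimizing $g(\frac12)$-geodesic to $y$ in time $\frac18$, and then waits at $y$. For a fixed tangent vector $v$, the flow equation gives $\int_{1/2}^1\ric(v,v)_+dt\le|v|_{1/2}^2$. So the average over $t_1$ of $\int\ric(\dot\gamma,\dot\gamma)_+dt$ is at most $CL^2$. If $c$ is small, it follows that
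\[\scal(y,t)\ge Q/4-CL^2-1\ge Q/8\qquad\text{for }t\in[\tfrac34,1].\]
Hence the set $W=B_0(x,L/2)$ has lost at least half of its volume at time $1$. By \eqref{mass},
\[\tfrac12\vol_0W\le\int_0^1\!\!\int_Wu\le\frac{C\lambda}{A'}\vol_0B_0(x,\beta\sqrt{A'}).\]
Bishop-Gromov gives $(Q/A')^{n/2}\le C\lambda/A'\le C\lambda^{-n}$, which is the claim.

Apply the claim at all points and for all smaller values of $t_0$. In the original scaling, it says that the bound $t\|\R\|\le\lambda(t)^\alpha$ on an initial time interval implies $t\|\R\|\le\lambda(t)^{\alpha-1}$ on the first half of that interval. Start from $\alpha=a$ and repeat.
\end{proof}

\subsection{The curvature at the final time.}

To carry this improvement forward in time, we construct a function whose Hessian dominates most of the Ricci tensor. It plays the role of the Ricci potential in \cite{NT}. Put
\[s=2^{-a-1},\qquad K=\lambda^{n+2},\qquad D=K^{2n+2}=A^{1/4}.\]

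\begin{lem}\label{potential}
There is a smooth function $v$ on $B_0(x,A^2)$ such that, at time $s$,
\[\ric+\nabla^2v\le\tfrac18g,\qquad|v|\le D^2,\qquad|\nabla v|\le3D.\]
\end{lem}

\begin{proof}
On $[s,2s]$, Lemma \ref{early} and Shi's estimates give $\|\R\|\le K$ and $|\nabla^2\R|\le K^2$. Lemma \ref{harnack}, applied to the flow on $[0,2s]$, then gives
\begin{equation}\label{rough}
\R(X,Y,X,Y)+2P(X,Y,Y)\ge-C(K^2+A^{-10}|X|^2)|Y|^2.
\end{equation}
Let $s'=s+K^{-3}$. The metrics $g(t)$, $t\in[s,s']$, agree up to a factor $2$. In this proof, distances, balls and volumes without a subscript refer to $g(s')$.

We use a simplified form of Perelman's $\mathcal L$-length \cite{Per}. For a path $\gamma$ on $[s,s']$, let $E(\gamma)=\frac12\int|\dot\gamma|^2_{g(t)}dt$. Consider the variation $\exp^{g(t)}_{\gamma(t)}(\theta Y(t))$, and write $X=\dot\gamma$ and $Y'=\nabla^{g(t)}_XY$. The evolution of the Christoffel symbols gives
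\[E''(0)=\int|Y'|^2-\R(X,Y,X,Y)-2P(X,Y,Y)+(\nabla_X\ric)(Y,Y)\,dt.\]
Integrating the last term by parts and using \eqref{rough}, we get
\begin{equation}\label{second}
E''(0)\le\Big[\ric(Y,Y)\Big]_s^{s'}+C\int|Y'|^2+(K^2+A^{-10}|X|^2)|Y|^2dt.
\end{equation}
Let $E_z(y')$ be the least energy of a path from $z$ to $y'$. On $B(z,5D)$ it is at most $A$. Taking $Y=K^3(t-s)e$ with $e'=0$ in \eqref{second} shows that $\nabla^2E_z\le CK^3g$ there. Now define
\[f_y(z)=\min_{y'}\Big(E_z(y')+\frac{d(y,y')^2}{2K}\Big),\qquad\text{so that}\quad\frac{d(y,z)^2}{4K}\le f_y(z)\le\frac{d(y,z)^2}{2K}.\]
Suppose that $d(y,z)\le2D$. Among the minimizers, let $y'$ be one where $u(\cdot,s')$ is smallest. It lies in $\bar B(z,4D)$. Taking $Y'=0$ in \eqref{second}, and using Hessian comparison for $d(y,\cdot)^2$, we obtain in the barrier sense at $(z,s)$
\begin{equation}\label{fy}
\nabla^2f_y+\ric\le C\big(K^{-1}+u(y',s')\big)g.
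\end{equation}

We next show that the last term is small on average over $y$. Fix $z$. The functions $E_z$ and $d(y,\cdot)^2/2K$ are semiconcave and their sum is minimal at $y'$. So both are differentiable there, and $y=\exp_{y'}(K\nabla E_z)$. As in the Alexandrov-Bakelman-Pucci estimate \cite{Cab,WZ}, this map is Lipschitz on the set of minimizers, and Jacobi field comparison bounds its Jacobian by $C(1+K\cdot K^3)^n$. We apply the area formula, and then \eqref{mass} with $A'=\lambda^{n+1}$, $t_1=2s$ and $L=5D$. This gives
\begin{equation}\label{abp}
\fint_{B(z,2D)}u(y',s')\,dy\le CK^{4n}\fint_{B(z,4D)}u(\cdot,s')\le CK^{4n}\lambda D^{-2}\le K^{-1}.
\end{equation}

Let $\chi$ be smooth, concave and nondecreasing, with $\chi'=1$ on $[0,D^2/2K]$ and $\chi=0$ on $[D^2/K,\infty)$. Set
\[v_0(z)=\int\chi(f_y(z))\,\frac{dy}{\vol B(y,D)}.\]
The integrand vanishes outside $B(z,2D)$, and $\chi'(f_y(z))=1$ for $y\in B(z,D)$. So $|v_0|\le CD^2/K$. The functions $f_y$ are uniformly semiconcave, so we may integrate \eqref{fy} in $y$. With \eqref{abp} and $\ric\ge-C\kappa g$, this gives $\nabla^2v_0+c\ric\le CK^{-1}g$.

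Let $v$ be a smoothing of $v_0/c$, constructed on a slightly larger ball than required. It has the first two properties. The gradient bound follows from $|v|\le D^2$ and $\nabla^2v\le\frac14g$, by following a geodesic of length $D$ in the direction $-\nabla v$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{apriori}]
Extend $v$ to $[s,1]$ by solving $\partial_tv=\Delta v$ on a smooth domain containing $B_0(x,3A)$, keeping the boundary values fixed. Then $|v|\le D^2$. Since $\|\R\|\le CA$ on $[s,1]$, interior estimates at scale $A^{-1/2}$ give the crude bounds $|\nabla v|\le A^2$ and $|\nabla^2v|\le A^3(t-s)^{-1/2}$ on $B_0(x,2A)$.

The function $(|\nabla v|^2-9D^2)_+$ is a subsolution of the heat equation and vanishes at time $s$. By \eqref{point}, $|\nabla v|\le4D$ on $B_1(x,1)$ at time $1$.

The tensors $\ric$, $\nabla^2v$ and $g+2(t-s)\ric$ solve the Lichnerowicz heat equation. Hence so does
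\[H=\tfrac18\big(g+2(t-s)\ric\big)-\ric-\nabla^2v.\]
In an evolving orthonormal frame this reads $(\partial_t-\Delta)H_{ij}=2\R_{ikjl}H_{kl}$. Let $w$ be the negative part of the least eigenvalue of $H$. It vanishes at time $s$. Where $w>0$, diagonalize $H$ with $H_{11}=-w$. Then
\[(\partial_t-\Delta)w\le2\ric_{11}w-2\sum_k\R_{1k1k}(H_{kk}+w)\le\scal\cdot w+C\ell|H|.\]
So \eqref{point} applies with $F=C\kappa A^3$, and $w\le1$ on $B_1(x,1)$ at time $1$.

Let $Q$ be the largest eigenvalue of $\ric$ at $(x,1)$, and assume $Q>0$. Follow the geodesic in the corresponding direction. Since $|\nabla\ric|\le CA^{3/2}$, we have $\ric(\dot\gamma,\dot\gamma)\ge Q/2$ over a length $l=cQA^{-3/2}\le1$. Integrating $H(\dot\gamma,\dot\gamma)\ge-1$ gives $\frac38Ql\le2l+8D$. Therefore
\[Q\le CA^{3/4}D^{1/2}=CA^{7/8}.\]
By \eqref{u}, $\|\R\|\le CA^{7/8}\le\lambda^{a-1}$ at $(x,1)$.
\end{proof}

\subsection{Construction of the flow.}

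\begin{proof}[Proof of Proposition \ref{local}]
We return to the original scaling and follow the extension scheme of \cite{Ho,ST}. We construct flows which satisfy \eqref{better} on $U_k\times(0,t_k]$, where $U_k=\{x:\bar B_0(x,r_k)\subset U\}$. Hochard's lemma provides the first one, with $r_1=\frac1{20}$ and some tiny $t_1>0$.

Given the $k$-th flow, let $Q=\lambda(t_k)^{a-1}/t_k$. Hochard's lemma continues the flow up to $t_{k+1}=\min\{T,t_k+c/Q\}$ with $\|\R\|\le CQ$, away from the boundary of $U_k$. On the new time interval, $\partial_t\ell\le\Delta\ell+CQ\ell$ and $\ell\le CQ$. Moreover $e^{CQ(t-t_k)}\cosh(\sqrt Q\,d_t(x,\cdot))$ is a supersolution of the heat equation. If $\bar B_0(x,t_k^{1/3})\subset U_k$, the maximum principle thus gives
\[\ell(x,t)\le C\lambda(t_k)^{N-1}+CQ\exp\big(-c\sqrt Q\,t_k^{1/3}\big)\le\lambda(t)^N,\]
because $t_k^{-1}\le Q\le t_k^{-2}$. So \eqref{control} holds at such points up to time $t_{k+1}$. Proposition \ref{apriori} restores \eqref{better}, with $r_{k+1}=r_k+3t_k^{1/3}$.

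At most $Ct^{-1/100}$ of the times $t_k$ lie in an interval $[t,2t]$. So $T$ is reached after finitely many steps, and $\sum3t_k^{1/3}\le CT^{1/4}<\frac1{20}$.
\end{proof}

\section{Proof of Theorem \ref{main}.}\label{proofmain}

We have to pass from scale one to small scales. At most scales a ball looks like $\mathbb R^j$ times a cone. Away from $\mathbb R^j$, the manifold almost splits one more direction. There we smooth it at a large scale by induction, and use a dilation to pull this information back to much smaller scales. Near $\mathbb R^j$, the Bianchi identity prevents the curvature from concentrating in codimension greater than two. We begin with these two mechanisms.

\subsection{Pulling back a smoothing.}

\begin{dfn}
Let $\rho\le\frac12$. The ball $B(p,1)$ is \emph{$\rho$-smoothable} if it carries a metric $h\le2g$ with $\|\R(h)\|\le\rho^{-2}$, such that $B_h(x,\rho)$ is relatively compact in $B_g(x,10^{-3})$ for all $x\in B(p,\frac12)$. For other radii, the notion is defined by rescaling.
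\end{dfn}

If Proposition \ref{local} applies with $U=B(p,\frac32)$, then $B(p,1)$ is $T$-smoothable, with $h=g(T)$.

\begin{lem}\label{pull}
Let $(M,g)$ and $(M',g')$ be complete $n$-manifolds with $\sec\ge-1$, and let $B(y',1)\subset M'$ be $\rho$-smoothable. Let $\Psi:B(y,1)\to M'$ be a smooth embedding with $|d\Psi|\le2$ and $d(\Psi(y),y')\le10^{-3}$, which changes distances by at most $10^{-3}$. Then $\Theta(y,r)\le\rho^{-C}$ for all $r\le\frac1{10}$.
\end{lem}

\begin{proof}
Fix $x\in B(y,\frac1{10})$. The open set $\Psi(B(x,\frac1{100}))$ has no boundary point in $B(\Psi(x),\frac1{200})$, so it contains this ball. Hence
\[\pi=\Psi^{-1}\circ\exp^h_{\Psi(x)}\]
is a local diffeomorphism on the Euclidean ball of radius $\rho$ in $T_{\Psi(x)}M'$. We give this ball the metric $\hat g=\pi^*g$. By Rauch comparison, $\hat g$-lengths are at least a quarter of Euclidean lengths. We claim that
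\begin{equation}\label{rewind}
\vol\hat B(0,r)\ge c\rho^{2n}r^n\qquad\text{for }r\le r_0:=\rho/100.
\end{equation}
Lemma \ref{count} then gives $\Theta(x,r)\le C\rho^{-2n}$ for $r\le r_0$, and the lemma follows by covering.

\emph{A non-collapsed point.} By Lebesgue's covering theorem, any continuous map from the closed Euclidean ball of radius $\rho/2$ to an $(n-1)$-complex has a fiber of diameter at least $c\rho$. So Theorem \ref{width} provides a point $\hat z$ in this ball with $\vol\hat B(\hat z,r_0)\ge c\rho^n$. The ball $\hat B(\hat z,10r_0)$ is relatively compact. We have no control on the $\hat g$-distance from $\hat z$ to $0$, so we will compare the two points by moving loops in $M$.

Join $z=\pi(\hat z)$ to $x$ by a minimizing geodesic. Let $q$ be its point at distance $\min\{r_0,d(z,x)\}$ from $z$, and let $\hat q$ be obtained by lifting from $\hat z$. Put $s=c\rho^2$ with $c$ small, and let $m$ be the number of points in $\pi^{-1}(q)\cap\hat B(\hat q,2s)$. Bishop-Gromov and Lemma \ref{count} give
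\[m\vol B(q,s)\ge\vol\hat B(\hat q,s)\ge c\rho^{2n}.\]
Joining $\hat q$ to these $m$ points and projecting, we get $m$ loops at $q$ of length less than $2s$.

\emph{Moving the loops.} Consider two loops of length at most $r_0$, based at the same point of $B(y,\frac14)$. Call them equivalent if their images by $\Psi$, lifted from the origin by the exponential map of $h$ at the base point, end at the same vector. Our $m$ loops are pairwise inequivalent. Indeed, the exponential map of $h$ at $\Psi(q)$ factors through the exponential map of $(\exp^h_{\Psi(x)})^*h$ at $\hat q$. Under a continuous deformation of such loops and of their base point, equivalence is an open and closed condition, because the exponential maps are local diffeomorphisms.

Now apply the dilations $\Phi_z^k$, starting at $k=1$, until $q$ reaches $x$. This needs $k\le1/\rho$, so the loops always have length at most $Cs/\rho\le r_0$. We obtain $m$ inequivalent loops at $x$, hence $m$ points in $\pi^{-1}(x)\cap\hat B(0,2r_0)$. By Lemma \ref{count},
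\[\vol\hat B(0,3r_0)\ge m\vol B(x,r_0)\ge c\rho^nm\vol B(q,s)\ge c\rho^{3n}.\]
Bishop-Gromov now gives \eqref{rewind}.
\end{proof}

\subsection{Sets which carry the scalar curvature.}

Assume that $M$ is complete with $\sec\ge-1$. Put $S=\scal+n^2>0$ and $G=\frac12Sg-\ric-ng$. Thus $G$ is the Einstein tensor of $\R+\frac n{n-1}\Id$, and
\begin{equation}\label{einstein}
\dv G=0,\qquad0\le G\le\tfrac12Sg,\qquad\tr G=\tfrac{n-2}2S.
\end{equation}
So $G$ behaves like a minimal submanifold of codimension two. The next lemma is the corresponding Heintze-Karcher inequality.

\begin{lem}\label{tube}
Let $Z\subset B(p,\frac14)$ be a Borel set with $\int_ZS\ge\alpha\int_{B(p,1/2)}S$. Then, for $\theta\in(0,1)$, the $\theta$-neighbourhood of $Z$ has volume at least $c(n,\alpha)\theta^2\vol B(p,1)$.
\end{lem}

\begin{proof}
We use optimal transport, for which we refer to \cite{CMS}. Let $\nu$ be the probability measure proportional to $S\,d\vol$ on $Z$. Let $T_t=\exp(-t\nabla\ph)$, where $T_1$ is the optimal map from $\nu$ to the normalized volume of $B(p,\frac14)$. The potential $\ph$ is an infimum of functions $\frac12d(y,\cdot)^2+\text{const}$ with $y\in\bar B(p,\frac14)$. So on $B(p,\frac12)$ we have $|\nabla\ph|\le1$, and $W=2g-\nabla^2\ph$ is a nonnegative tensor-valued measure.

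Let $\psi$ be a cutoff function supported in $B(p,\frac12)$ and equal to $1$ on $B(p,\frac14)$. By \eqref{einstein},
\[\int\psi\langle G,W\rangle=2\int\psi\tr G+\int G(\nabla\psi,\nabla\ph)\le C\int_{B(p,1/2)}S.\]
From now on $W$ denotes the absolutely continuous part. By \eqref{einstein} again, $\langle G,W\rangle$ is at least $S/2$ times the sum of the $n-2$ smallest eigenvalues of $W$. These eigenvalues are therefore at most $C/\alpha$ on a set $Z'$ with $\nu(Z')\ge\frac12$.

At almost every point of $Z'$, the differential $J(t)=dT_t$ is an invertible matrix of Jacobi fields for $t\in[0,1]$. The symmetric matrix $\Sigma=J'J^{-1}$ satisfies $\Sigma'+\Sigma^2\le1$ and $\Sigma(0)=-\nabla^2\ph$. Hence $\Sigma(t)\le W+1$ and $\Sigma(t)\le1+1/t$. We use the first bound for $n-2$ eigenvalues and the second for the other two. This gives $(\log\det J)'\le C(n,\alpha)+2/t$. Since $T_\theta$ and $T_1$ are injective almost everywhere, the change of variables formula yields
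\[\vol T_\theta(Z')\ge c(n,\alpha)\theta^2\vol T_1(Z')\ge\tfrac12c(n,\alpha)\theta^2\vol B(p,\tfrac14).\]
The set $T_\theta(Z')$ lies in the $\theta$-neighbourhood of $Z$.
\end{proof}

\subsection{The induction.}

Let $M$ be complete with $\R\ge_\cC-\eps\Id$. We say that $p$ is \emph{$(j,\delta)$-strained at scale $r$} if $\eps r^2\le\delta^4$ and there are points $a_1,a_1',\dots,a_j,a_j'$ at distance at least $r/\delta$ from $p$ with the following property. Their comparison angles at $p$, in curvature $-\eps$, exceed $\pi-\delta$ for the pairs $a_k,a_k'$, and exceed $\frac\pi2-\delta$ for all other pairs.

We recall some standard facts \cite{BGP}. The property passes to smaller scales. The points can be taken at distance exactly $r/\delta$. All points of $B(p,2r)$ are $(j,\delta')$-strained at scale $r$, where $\delta'\to0$ as $\delta\to0$. No point is $(n+1,\delta)$-strained if $\delta$ is small.

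\begin{prop}\label{induction}
For $0\le j\le n+1$, there are $\delta_j>0$ and $C_j\ge1$, depending only on $n$, with the following property. If $p$ is $(j,\delta_j)$-strained at scale $r$, then $B(p,r)$ is $\Theta(p,2r)^{-C_j}$-smoothable.
\end{prop}

\begin{proof}
The case $j=n+1$ is empty. We assume the case $j+1$ and prove the case $j$. Put $\theta_0=\delta_{j+1}/20$. We call a point \emph{$r$-good} if it is $(j+1,\delta_{j+1}/2)$-strained at scale $\theta_0r$. This asks for straining points at distance $r/10$.

For $r\le r'$, we say that $(r,r')$ is \emph{$\eta$-conical at $p$} if $\eps r'^2\le\eta^4$ and the dilation $\Phi=\Phi_p^{r'/r}$ satisfies
\[\Big|\frac{d(\Phi x_1,\Phi x_2)}{r'}-\frac{d(x_1,x_2)}r\Big|\le\eta\qquad\text{for }x_1,x_2\in\bar B(p,r/\eta).\]

\medskip\noindent\textbf{Step 1.} \emph{For each $\eta>0$ there is $k(\eta)$ such that the following holds if $\eps$ is small in terms of $\eta$. For any $p$, the dyadic scales $r\le1$ can be divided into at most $k(\eta)$ intervals, so that any two scales in one interval are $\eta$-conical at $p$.}

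The spaces $Z_r=(\bar B(p,r/\eta),d/r)$ belong to a precompact family which depends only on $n$ and $\eta$. The dilations are surjections $Z_r\to Z_{r'}$, compatible with composition, whose Lipschitz bounds tend to $1$ as $\eps\to0$. Recall that a $1$-Lipschitz surjection of a compact space onto itself is an isometry. By compactness, there is $\eta'>0$ such that the dilation changes distances by at most $\eta/2$ whenever $Z_r$ and $Z_{r'}$ are $\eta'$-close and $\eps$ is small.

Divide the family into $k(\eta)$ classes of Gromov-Hausdorff diameter less than $\eta'$. Let $r_1$ be the largest scale not yet assigned. Take as the next interval all $r\le r_1$ such that some $r''\le r$ is in the class of $r_1$. The dilation between two scales of this interval is a factor of some map $Z_{r''}\to Z_{r_1}$ which almost preserves distances. All factors are surjective and almost $1$-Lipschitz, so it changes distances by at most $\eta$. No class is used twice.

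\medskip\noindent\textbf{Step 2.} \emph{There are $\eta_0>0$ and $E\ge1$, depending only on $n$, with the following property. If $(r,r')$ is $\eta_0$-conical at $q$, and $y\in B(q,3r)$ is $r$-good, then}
\begin{equation}\label{transfer}
\Theta(y,\theta_0r/10)\le\Theta\big(\Phi_q^{r'/r}(y),2\theta_0r'\big)^E.
\end{equation}

If $\eta_0$ is small, the images of the straining points show that $y'=\Phi_q^{r'/r}(y)$ is $(j+1,\delta_{j+1})$-strained at scale $\theta_0r'$. By induction, $B(y',\theta_0r')$ is $\Theta(y',2\theta_0r')^{-C_{j+1}}$-smoothable. Rescale $B(y,\theta_0r)$ and $B(y',\theta_0r')$ to unit size, and apply Lemma \ref{pull} to a smooth embedding close to the dilation. Note that \eqref{transfer} does not deteriorate as $r/r'\to0$.

\medskip\noindent\textbf{Step 3.} \emph{For each $\sigma\in(0,1)$, there are a dyadic $\theta<\frac1{10}$ and constants $\eta_1,H>0$ with the following property. Let $p$ be $(j,\eta_1)$-strained at scale $r$, and let $(r/2,r)$ be $\eta_1$-conical at $p$. Let $\Gamma\ge2$ satisfy $\Theta(y,\theta_0r/10)\le\Gamma$ for all $r$-good $y\in B(p,3r)$. Then}
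\begin{equation}\label{onestep}
\Theta(p,\theta r)\le\theta^{-\sigma}\Theta(p,r)+H\Gamma^E.
\end{equation}

Fix $\theta$, to be chosen at the end. Suppose that \eqref{onestep} fails for a sequence $(M_i,p_i)$ with $r=1$, $\eta_1\to0$ and $H\to\infty$. By Bishop-Gromov, $\Theta(p_i,1)/\Gamma_i^E\to\infty$. Pass to a subsequence. By the splitting theorem, $(M_i,p_i)$ converges to $(\mathbb R^j\times Y,p)$, with $p=(0,o)$. The measures $d\vol/\vol B(p_i,1)$ converge to a measure $\nu$, which is the product of Lebesgue measure and a measure on $Y$ \cite[Proposition 1.35]{CC}. The probability measures proportional to $S\,d\vol$ on $B(p_i,1)$ converge to a measure $\mu$. The failure of \eqref{onestep} implies that $\mu(\bar B(p,\theta))>0$. Let $\Pi=\mathbb R^j\times\{o\}$.

\emph{On $B(p,1)$, the measure $\mu$ is carried by $\Pi$.} In the limit, $\Phi_p^2$ doubles all distances. Gradient flows respect the product, so the same is true of $\Phi_q^2$ for every $q\in\Pi$. Let $y\notin\Pi$, and let $q$ be its projection to $\Pi$. Since $\Phi_q^2$ is injective, $y$ is the midpoint of a minimizing geodesic from $q$ to $\Phi^2_q(y)$. Together with the $j$ Euclidean directions, this geodesic shows that points $y_i\to y$ are $s$-good for large $i$, for any fixed $s\le5\,d(y,\Pi)$.

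Suppose now that $y\in B(p,1)$, and choose a dyadic $s\le1$ with $s/2<d(y,\Pi)\le s$. For large $i$, the pair $(s,1)$ is $\eta_0$-conical at points $q_i\to q$. The point $\Phi_q^{1/s}(y)$ lies in $B(p,2)$, at distance more than $\frac12$ from $\Pi$. So the $2\theta_0$-ball around $\Phi_{q_i}^{1/s}(y_i)$ consists of $1$-good points of $B(p_i,3)$. By \eqref{transfer}, $\Theta(y_i,\theta_0s/10)\le(C\Gamma_i)^E$, which is negligible compared with $\Theta(p_i,1)$. Hence $\mu$ vanishes near $y$.

\emph{On $B(p,\frac34)$, the measure $\mu$ is a multiple of the Lebesgue measure of $\Pi$.} In this paragraph all integrals are divided by $\int_{B(p_i,1)}S$, so that the volume of $B(p_i,1)$ is $o(1)$. Let $f_k,f_k'$ be smoothings of the distances to the straining points $a_k,a'_k$, normalized to vanish at $p_i$. Let $X_k,X_k'$ be their gradients. By comparison, we have uniformly on $B(p_i,1)$
\[\nabla X_k,\ \nabla X_k'\le o(1)g,\qquad X_k+X_k'=o(1),\qquad\langle X_k,X_l\rangle=\delta_{kl}+o(1).\]
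The map $f=(f_1,\dots,f_j)$ converges to Euclidean coordinates on the first factor.

Fix $k$ and drop this index. Let $\psi\ge0$ be uniformly Lipschitz and supported in $B(p_i,\frac9{10})$. By semiconcavity, the integral of $|\nabla X|+|\nabla X'|$ over this ball is at most a constant times the volume, so it is $o(1)$. Bochner's formula reads
\[-\ric(X,X')=\tr(\nabla X\circ\nabla X')-\dv X\dv X'-\dv\big(\nabla_XX'-(\dv X')X\big).\]
The trace of a product of nonnegative matrices is at most the product of their traces. So the first two terms on the right add up to at most $C(1+|\nabla X|+|\nabla X'|)$. Integrating against $\psi$, and using $|\ric|\le CS$, we get $\int\psi\ric(X,X)\le o(1)$. Since $0\le\ric+ng\le Sg$, the Cauchy-Schwarz inequality shows that $\int|\ric(X)|=o(1)$ on $B(p_i,\frac56)$.

Now let $\psi$ be supported in $B(p_i,\frac56)$. By \eqref{einstein},
\[\int G(\nabla\psi,X)=-\int\psi\langle G,\nabla X\rangle\ge-o(1),\]
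and the same holds for $X'$. As $X+X'=o(1)$, the left hand side is $o(1)$. It follows that $\int S\langle\nabla\psi,X\rangle=o(1)$. Take for $\psi$ the product of $\chi\circ f$ with a cutoff equal to $1$ on $B(p_i,\frac45)$, where $\chi\ge0$ is smooth and supported in the $\frac34$-ball of $\mathbb R^j$. Since $\mu$ is carried by $\Pi$, we find in the limit $\int\partial_k\chi\,d\mu=0$. This holds for every $k$, which proves the claim.

\emph{Conclusion.} We now know that $\mu(\bar B(p,\theta))\le C\theta^j$, and that $\mu(B(p,\frac14))=2^{-j}\mu(\bar B(p,\frac12))>0$. Apply Lemma \ref{tube}, with $\alpha=2^{-n-1}$, to the part of $B(p_i,\frac14)$ which corresponds to the $\theta$-neighbourhood of $\Pi$. It shows that the $3\theta$-neighbourhood of $\Pi$ meets $B(p,1)$ in a set of $\nu$-measure at least $c\theta^2$. Since $\nu$ is a doubling product measure, $\nu(B(p,\theta))\ge c\theta^{j+2}$. Therefore
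\[\limsup_{i\to\infty}\frac{\Theta(p_i,\theta)}{\Theta(p_i,1)}\le\frac{\theta^2\mu(\bar B(p,\theta))}{\nu(B(p,\theta))}\le C,\]
where $C$ does not depend on $\theta$. This is a contradiction if $\theta^{-\sigma}>C$.

\medskip\noindent\textbf{Step 4.} We finish the induction. Scale so that $r=1$, and let $\Lambda=\Theta(p,2)$. Fix $\sigma$, to be chosen below, and take $\theta,\eta_1,H$ from Step 3. Choose $\delta_j$ so small that Step 1 applies to both $\eta_0$ and $\eta_1$, and that every $x\in B(p,\frac32)$ is $(j,\eta_1)$-strained at scale $1$. Fix such an $x$.

Divide the dyadic scales $r\le\frac1{16}$ into at most $k_0=k(\eta_0)$ intervals, using Step 1 at $x$ with $\eta_0$. Let $J$ be one of them, with largest scale $r_1$. By \eqref{transfer}, for all $r\in J$ we can take the same constant $\Gamma=\Theta(x,4r_1)^C$ in Step 3. By Step 1 with $\eta_1$, the inequality \eqref{onestep} then holds for all but $k(\eta_1)$ scales of $J$. At these exceptional scales we use Bishop-Gromov instead. Iterating, we get
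\[\Theta(x,r)\le C(n,\sigma)\Big(\frac{r_1}r\Big)^\sigma\Theta(x,4r_1)^{E'}\qquad\text{for }\inf J\le r\le4r_1,\ r>0.\]
Here $E'\ge1$ depends only on $n$. We chain these estimates over the intervals, starting from $\Theta(x,\frac14)\le C\Lambda$. With $E''=(E')^{k_0}$, this gives
\[\Theta(x,r)\le C(n,\sigma)\Lambda^{E''}r^{-\sigma E''}\qquad\text{for }r\le\tfrac14.\]
The exponent $E''$ does not depend on $\sigma$, so we may choose $\sigma=1/(bE'')$. Proposition \ref{local} then applies on $U=B(p,\frac32)$, with $\Lambda^C$ in place of $\Lambda$. It shows that $B(p,1)$ is $\Lambda^{-C}$-smoothable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every point is $(0,\delta_0)$-strained at scale $r_0=\delta_0^2$, and $\Theta(x,2r_0)\le C\Lambda$. By Proposition \ref{induction}, all balls of radius $r_0$ are $\Lambda^{-C}$-smoothable. Lemma \ref{pull}, with $\Psi$ the identity, gives
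\begin{equation}\label{morrey}
\Theta(x,r)\le\Lambda^C\qquad\text{for all }x\in M,\ r\le1.
\end{equation}
So Proposition \ref{local} applies with $\sigma=0$, and $\Lambda^C$ in place of $\Lambda$, on any bounded open set. If $M$ is compact we take $U=M$. Otherwise we exhaust $M$ by balls and pass to a limit, using Chen's local estimate \cite{Ch} and Shi's estimates as in \cite{ST,LT}. The limit flow satisfies \eqref{control}. It is complete because distances shrink by a bounded amount.

It remains to obtain the factor $\eps$. Apply \eqref{point} to $w=\ell$ with $s=0$, at all points and for all $t_0\le T$. Scaling back, we get $\sup\ell\le CA^n\eps+CA^{-21}\sup\ell$, where $A=\Lambda^C$ is large. Since $\sup\ell$ is finite by \eqref{control}, we conclude that $\ell\le\Lambda^C\eps$.
\end{proof}

\section{Applications.}\label{appl}

\subsection{Bounded covering geometry.}

\begin{proof}[Proof of Theorem \ref{equiv}]
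Theorem \ref{main} gives $1\Rightarrow3$. Lemma \ref{count} and Bishop-Gromov give $4\Rightarrow2$, and $2\Rightarrow1$ is trivial.

Assume 3. Taking $h=g(t)$ for a small uniform $t$, we see that all unit balls are $\rho$-smoothable with a uniform $\rho$. So \eqref{rewind} holds at every point $x$, with $\Psi$ the identity. The metric $h$ is complete and has curvature at most $\rho^{-2}$ in norm. By \cite{CFG} (see also \cite[Section 3]{HRW}), there are $c_1,c_2>0$, depending only on $n$, such that the universal cover of $B_h(x,c_1\rho)$ has injectivity radius at least $c_2\rho$ at a lift of $x$.

Let $r=c\rho$ with $c$ small. The $m$ points of $\pi^{-1}(x)\cap\hat B(0,2r)$ define loops at $x$ which are pairwise non-homotopic in $B_h(x,c_1\rho)$, hence in the smaller set $B_g(x,4r)$. In the universal cover of $B_g(x,4r)$, the $3r$-ball around a lift of $x$ thus has volume at least
\[m\vol B(x,r)\ge\vol\hat B(0,r)\ge c\rho^{3n}.\]
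Property 4 follows by Bishop-Gromov.
\end{proof}

\subsection{Closed manifolds with bounded mean scalar curvature.}

Let $(M,g)\in\mathcal F(n,D,\Lambda)$. The scalar curvature is bounded from below, so by Bishop-Gromov its average on unit balls is at most $C(n,D)\Lambda$. Theorem \ref{main} gives a flow on $[0,T]$ with $\|\R\|\le A/t$ and $g(t)\le2g$, where $A$ and $1/T$ are at most $\Lambda^{C(n,D)}$.

\begin{proof}[Proof of Corollary \ref{finite}]
A multiple of $g(T)$ has the required curvature and diameter bounds. For $t\le T$ we have
\[2d_0\ge d_T\ge(t/T)^{CA}d_t\ge(t/T)^{CA}\big(d_0-C\sqrt{At}\big).\]
As in \cite{ST}, choosing $t=\min\{T,c\,d_0^2/A\}$ shows that $d_0$ and $d_T$ are uniformly bi-H\"older. Statement 2 then follows from the Arzel\`a-Ascoli theorem. Statement 1 follows from the theorem of Petrunin and Tuschmann \cite{PT}: closed simply connected $n$-manifolds with finite $\pi_2$, $|\sec|\le1$ and bounded diameter fall into finitely many diffeomorphism types.
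\end{proof}

\begin{proof}[Proof of Corollary \ref{volume}]
Computing the nonzero characteristic number with the metric $g(T)$, we get
\[1\le C(A/T)^{n/2}\vol(M,g(T))\le\Lambda^{C(n,D)}\vol(M,g).\]
With this volume bound, the second statement follows from \cite[Corollary 3]{BCRW}. That result provides a metric with $\R\ge_\cC0$ on any closed manifold with $\diam\le D$, $\vol\ge v$ and $\R\ge_\cC-\eps(n,D,v)\Id$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCRW} R. Bamler, E. Cabezas-Rivas, B. Wilking, The Ricci flow under almost non-negative curvature conditions, \emph{Invent. Math.} 217 (2019).
\bibitem{BW} C. B\"ohm, B. Wilking, Manifolds with positive curvature operators are space forms, \emph{Ann. of Math.} 167 (2008).
\bibitem{Br} S. Brendle, A generalization of Hamilton's differential Harnack inequality for the Ricci flow, \emph{J. Differential Geom.} 82 (2009).
\bibitem{BGP} Yu. Burago, M. Gromov, G. Perelman, A. D. Alexandrov spaces with curvature bounded below, \emph{Russian Math. Surveys} 47 (1992).
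\bibitem{CRW} E. Cabezas-Rivas, B. Wilking, How to produce a Ricci flow via Cheeger-Gromoll exhaustion, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{Cab} X. Cabr\'e, Nondivergent elliptic equations on manifolds with nonnegative curvature, \emph{Comm. Pure Appl. Math.} 50 (1997).
\bibitem{CL} P.-Y. Chan, M.-C. Lee, Volume growth and gap theorem for manifolds with non-negative complex sectional curvature, arXiv:2611.24575.
\bibitem{CC} J. Cheeger, T. Colding, On the structure of spaces with Ricci curvature bounded below I, \emph{J. Differential Geom.} 46 (1997).
\bibitem{CFG} J. Cheeger, K. Fukaya, M. Gromov, Nilpotent structures and invariant metrics on collapsed manifolds, \emph{J. Amer. Math. Soc.} 5 (1992).
\bibitem{Ch} B.-L. Chen, Strong uniqueness of the Ricci flow, \emph{J. Differential Geom.} 82 (2009).
\bibitem{CMS} D. Cordero-Erausquin, R. McCann, M. Schmuckenschl\"ager, A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb, \emph{Invent. Math.} 146 (2001).
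\bibitem{GW} R. Greene, H. Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions, \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979).
\bibitem{Gu} L. Guth, Volumes of balls in Riemannian manifolds and Uryson width, arXiv:1504.07886.
\bibitem{Ha} R. Hamilton, The Harnack estimate for the Ricci flow, \emph{J. Differential Geom.} 37 (1993).
\bibitem{Ho} R. Hochard, Ph.D. thesis, Universit\'e de Bordeaux, 2019.
\bibitem{HKRX} H. Huang, L. Kong, X. Rong, S. Xu, Collapsed manifolds with Ricci bounded covering geometry, arXiv:1808.03774.
\bibitem{HRW} S. Huang, X. Rong, B. Wang, Collapsing geometry with Ricci curvature bounded below and Ricci flow smoothing, arXiv:2008.12419.
\bibitem{HW} S. Huang, B. Wang, Ricci flow smoothing for locally collapsing manifolds, arXiv:2008.09956.
\bibitem{Lai} Y. Lai, Ricci flow under local almost non-negative curvature conditions, \emph{Adv. Math.} 343 (2019).
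\bibitem{LT} M.-C. Lee, P. Topping, Three-manifolds with non-negatively pinched Ricci curvature, arXiv:2204.00504.
\bibitem{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky, R. Rotman, Filling metric spaces, arXiv:1905.06522.
\bibitem{NT} L. Ni, L.-F. Tam, K\"ahler-Ricci flow and the Poincar\'e-Lelong equation, arXiv:math/0211219.
\bibitem{Pa} P. Papasoglu, Uryson width and volume, \emph{Geom. Funct. Anal.} 30 (2020).
\bibitem{Per} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem{Pe1} A. Petrunin, Semiconcave functions in Alexandrov's geometry, \emph{Surveys in Differential Geometry} XI (2007).
\bibitem{Pe2} A. Petrunin, An upper bound for the curvature integral, \emph{St. Petersburg Math. J.} 20 (2009).
\bibitem{PT} A. Petrunin, W. Tuschmann, Diffeomorphism finiteness, positive pinching, and second homotopy, \emph{Geom. Funct. Anal.} 9 (1999).
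\bibitem{Ri} T. Richard, Lower bounds on Ricci flow invariant curvatures and geometric applications, \emph{J. Reine Angew. Math.} 703 (2015).
\bibitem{Shi} W.-X. Shi, Ricci flow and the uniformization on complete noncompact K\"ahler manifolds, \emph{J. Differential Geom.} 45 (1997).
\bibitem{Si} M. Simon, Ricci flow of non-collapsed three manifolds whose Ricci curvature is bounded from below, \emph{J. Reine Angew. Math.} 662 (2012).
\bibitem{ST} M. Simon, P. Topping, Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces, \emph{Geom. Topol.} 25 (2021).
\bibitem{WZ} Y. Wang, X. Zhang, An Alexandroff-Bakelman-Pucci estimate on Riemannian manifolds, \emph{Adv. Math.} 232 (2013).
\end{thebibliography}
\end{document}
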